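\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Bad}{\mathfrak B}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Resonance chains and gap lengths]{Resonance Chains and Gap Lengths: Sharp Decay Rates in the Supercritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the gap decay problem for analytic one-frequency Schr\"odinger operators with Diophantine frequency and positive Lyapunov exponent. Near an energy with exponent $L$ and acceleration $\omega$, the gap with label $m$ has length at most $\exp(-(L/\omega^2-o(1))|m|)$. The constant $L/\omega^2$ is optimal for every $\omega$. When $\omega=1$, it is the exact decay rate of the open gaps. For each $\omega\geqslant2$, it is attained by generic potentials in an open set. The same potentials have open gaps that decay faster than any exponential, so the lower bounds known for the almost Mathieu operator do not extend to higher acceleration.

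The proof writes the label as the area under an integer height function whose jumps are resonant sites. The extremal gaps are produced by moving the relative phases of the dual modes until all resonances form one nested chain.
\end{abstract}
\maketitle

\section{Introduction}

How large can a spectral gap be, given its label? In perturbation theory the answer comes from a single resonance. The gap with label $m$ couples two waves whose phases differ by $m\alpha$, and a coupling of that order is exponentially weak. At positive Lyapunov exponent, several pairs of waves may share an energy. Does the label still control the length? Which exponent appears? Can an open gap be much shorter than its label suggests? We show that Avila's acceleration answers these questions, and that it enters through its square.

\subsection{The gap decay problem}

Consider
\[
(H_{v,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n,\qquad n\in\Z,
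\]
where $v$ belongs to the Banach space $C^\omega_r$ of real functions on $\T$ with a bounded analytic extension to $|\Im x|<r$. Throughout, $\alpha$ is Diophantine: $\|n\alpha\|_\T\geqslant c|n|^{-\tau_0}$ for $n\ne0$ and some $c,\tau_0>0$. Write $\Sigma$ for the spectrum and $L(E;y)$ for the Lyapunov exponent at the phase $x+iy$, and set $L(E)=L(E;0)$. By \cite{Av15},
\[
L(E;y)=L(E)+2\pi\omega(E)|y|\qquad\text{for small }y,
\]
with an integer $\omega(E)$, the acceleration. An energy $E\in\Sigma$ is supercritical if $L(E)>0$, and then $\omega(E)\geqslant1$. For $m\ne0$, let $G_m$ be the interior of the set where the integrated density of states equals $\{m\alpha\}$. Every bounded gap is of this form \cite{JM82}. We call $G_m$ open if it is nonempty. We write $G_{m_j}\to E_*$ if these gaps are open, $|m_j|\to\infty$, and their endpoints tend to $E_*$.

Upper bounds on $|G_m|$ for small potentials go back to Moser--P\"oschel \cite{MP84}, Hadj Amor \cite{HA09} and Damanik--Goldstein \cite{DG14}. Leguil--You--Zhao--Zhou \cite{LYZZ} proved exponential decay for the subcritical gaps of typical potentials. They also treated the noncritical almost Mathieu operator, whose sharp asymptotics are due to Ge--You--Zhou \cite{GYZ24}. For that operator, self-duality reduces large coupling to small coupling.

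For general potentials, the supercritical theory has concentrated on the existence and spacing of gaps. The spectrum is homogeneous under a strong Diophantine condition \cite{DGSV}, and it is a Cantor set \cite{GS11,GJY26,HSY26}. To our knowledge, these works leave the following problem open.

\begin{problem}\label{p:upper}
Do the supercritical gaps of an arbitrary analytic potential decay exponentially in the label? What is the optimal rate?
\end{problem}

\begin{theorem}\label{t:upper}
Let $L(E_*)>0$ and $G_{m_j}\to E_*$. Then
\[
\liminf_{j\to\infty}\frac{-\log|G_{m_j}|}{|m_j|}\geqslant\frac{L(E_*)}{\omega(E_*)^2}.
\]
\end{theorem}

\begin{corollary}\label{c:all}
Suppose that $L>0$ on $\Sigma$, or that $v$ is typical in the sense of \cite{Av15,LYZZ}. Then $|G_m|\leqslant Ce^{-c|m|}$ for all $m\ne0$, with $C,c>0$ depending on $v$ and $\alpha$.
\end{corollary}

\subsection{Lower bounds and optimality}

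Goldstein asked for quantitative lower bounds on the gaps of the almost Mathieu operator, and \cite{LYZZ} gave exponential ones. Beyond that model, Li--Xu--Zhou \cite{LXZ26} proved that all gaps are open at supercritical energies of acceleration one. At higher acceleration, Li--Wang--Wang--Zhou \cite{LWWZ} showed that infinitely many gaps can collapse. The question should therefore be asked for open gaps.

\begin{problem}\label{p:lower}
Do the open supercritical gaps satisfy an exponential lower bound?
\end{problem}

The answer depends on the acceleration.

\begin{theorem}\label{t:one}
Let $L(E_*)>0$, $\omega(E_*)=1$ and $G_{m_j}\to E_*$. Then
\[
\lim_{j\to\infty}\frac{-\log|G_{m_j}|}{|m_j|}=L(E_*).
\]
\end{theorem}

\begin{theorem}\label{t:sharp}
Fix $k\geqslant2$, $\lambda>1$ and $r>0$. Every neighborhood of $2\lambda\cos(2\pi kx)$ in $C^\omega_r$ contains a nonempty open set $\mathcal U$ with the following property. For each $v$ in a residual subset of $\mathcal U$, one has $L>0$ on $\Sigma$, and:
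\begin{enumerate}
\item[(i)] there are gaps $G_{m_j}\to E_*$ with $\omega(E_*)=k$ and
\[
\frac{-\log|G_{m_j}|}{|m_j|}\longrightarrow\frac{L(E_*)}{k^2};
\]
\item[(ii)] there are open gaps $G_{m'_j}$ with $-\log|G_{m'_j}|/|m'_j|\to\infty$.
\end{enumerate}
\end{theorem}

The gaps of $2\lambda\cos(2\pi kx)$ itself decay at the rate $L/k$. Thus arbitrarily small perturbations lower the worst rate by a further factor $k$. This contrasts with the H\"older exponent of the integrated density of states, where the acceleration enters only to the first power \cite{HS22,YY26}. We prove optimality on the sets $\mathcal U$, and do not claim it for every potential of acceleration $k$.

\subsection{Main ingredients}

\subsubsection{The label as a signed sum}
Our starting point is the mechanism of \cite{LWWZ}. At acceleration $k$, the Aubry dual has $2k$ neutral modes \cite{GJYZ}. A gap label fixes only a signed sum of their phases, while a resonance concerns a difference of two phases. The authors of \cite{LWWZ} use the remaining freedom to avoid all resonances, which collapses the gap. We use it to impose as many resonances as possible.

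On the original lattice, each mode appears as a resonant site with a sign. Adding the signs from left to right gives a height function, and the label is the area under its graph (Propositions~\ref{p:height} and~\ref{p:label}). A stretch of length $\ell$ at nonzero height forces the gap to be shorter than about $e^{-L\ell}$. With $2k$ unit jumps and such stretches, the largest area is
\[
\bigl(1+2+\dots+k+\dots+2+1\bigr)\ell=k^2\ell .
\]
This is the origin of the square.

\subsubsection{Counting resonances}
We count resonances as zeros of a finite-volume matrix entry. The avalanche principle, the additivity of zero counts and the translation argument in Lemma~\ref{l:cap} come from Goldstein--Schlag \cite{GS01,GS08}. The relation between zeros and acceleration is due to Han--Schlag \cite{HS22}; see also \cite{HSY26}. We prove the versions needed here. The height function, and its comparison with the label and the gap length, are the new ingredients.

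\subsubsection{Prescribing a chain}
As in \cite[Lemma~6.4]{LWWZ}, the Hellmann--Feynman variations of distinct modes are linearly independent. We can therefore place all $2k$ resonances on one orbit, in any order. The order $+\dots+-\dots-$ gives the extremal gaps. Pairs of opposite orientation give short gaps whose contributions to the label cancel. The only result of \cite{LWWZ} that we use is its reducibility theorem, which enters Theorem~\ref{t:sharp} through Lemma~\ref{l:base}.

\section{Preliminaries}

\subsection{Transfer matrices}
Intervals $\Lambda=[p,q)$ consist of integers, and $\Lambda\Lambda'$ denotes the union of two consecutive intervals. For a solution of $H_{v,x}\psi=E\psi$, put $\vec\psi_p=(\psi_p,\psi_{p-1})^{\mathsf T}$. The transfer matrix is defined by $A_\Lambda(x)\vec\psi_p=\vec\psi_q$, and $A_n=A_{[0,n)}$. The pair $(v,E)$ is called the parameter and may be complex. Write
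\[
QA_\Lambda Q^{-1}=\begin{pmatrix}a_\Lambda&b_\Lambda\\c_\Lambda&d_\Lambda\end{pmatrix},\qquad
Q=\frac1{\sqrt2}\begin{pmatrix}1&i\\1&-i\end{pmatrix},\qquad
\beta_\Lambda=\frac{b_\Lambda}{a_\Lambda},\quad\gamma_\Lambda=\frac{c_\Lambda}{a_\Lambda}.
\]
Matrix multiplication gives
\begin{equation}\label{e:mult}
a_{\Lambda\Lambda'}=a_\Lambda a_{\Lambda'}(1+\beta_{\Lambda'}\gamma_\Lambda),\quad
\gamma_{\Lambda\Lambda'}-\gamma_{\Lambda'}=\frac{c_\Lambda}{a_{\Lambda'}a_{\Lambda\Lambda'}},\quad
\beta_{\Lambda\Lambda'}-\beta_{\Lambda}=\frac{b_{\Lambda'}}{a_{\Lambda}a_{\Lambda\Lambda'}}.
\end{equation}
For real parameters, $d(x)=\overline{a(\bar x)}$ and $c(x)=\overline{b(\bar x)}$. If $x$ is also real, identify $\R^2$ with $\mathbb C$. Then $Az=az+b\bar z$, $|a|^2-|b|^2=1$, $\|A\|=|a|+|b|$, and
\begin{equation}\label{e:arg}
\arg(Az)=\arg z+\arg a+\arg(1+\beta\bar z/z),\qquad \Re(1+\beta\bar z/z)>0.
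\end{equation}
The most expanded direction $z$ satisfies $\beta\bar z/z>0$. Its image $Z$, the \emph{long axis} of $A$, satisfies $\bar Z/Z=\gamma/|\gamma|$.

\subsection{Solutions in the spectrum and in a gap}
A real solution is \emph{peaked at $p$} if $|\vec\psi_n|\leqslant|\vec\psi_p|=1$ for all $n$. If $E\in\Sigma$, some phase admits a bounded solution \cite{Jo86}. By compactness, some phase then admits a solution peaked at $0$.

Suppose that $|\vec\psi|=1$ at the junction of $\Lambda$ and $\Lambda'$, and that $|\vec\psi|\leqslant K$ at the two outer ends. In an orthonormal basis beginning with $\vec\psi$, the first column of $A_{\Lambda'}$ and the second row of $A_\Lambda$ have norm at most $K$. Hence
\begin{equation}\label{e:peak}
\|A_{\Lambda\Lambda'}\|\leqslant K\bigl(\|A_\Lambda\|+\|A_{\Lambda'}\|\bigr).
\end{equation}

Now let $E\in G_m$ and $\dist(E,\Sigma)\geqslant g$. Let $U$ be the solution that is square summable at $-\infty$, and let $u(x)\in\R\mathbb P^1$ be the direction of $\vec U_0$. The map $u$ is continuous and has degree $\pm m$ \cite{JM82,Jo86}. Since $\|(H_{v,x}-E)(U\mathbf 1_{(-\infty,q)})\|=|\vec U_q|$, we have $|\vec U_p|\leqslant|\vec U_q|/g$ for $p<q$. It follows that
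\begin{equation}\label{e:lock}
\angle\bigl(u(x+q\alpha),\ \text{long axis of }A_{[p,q)}(x)\bigr)\leqslant\frac{C}{g\|A_{[p,q)}(x)\|}.
\end{equation}
The same bound compares the solution that is square summable at $+\infty$, at the site $p$, with the most contracted direction of $A_{[p,q)}(x)$.

\subsection{Finite-scale estimates}
Fix a real parameter $(v_*,E_*)$ with exponent $L>0$ and acceleration $k\geqslant1$, and fix a small $\delta>0$. Constants $C$ do not depend on $\delta$ or on the scales. All scales are large in terms of $\delta$. The symbol $e^{\pm C\delta\ell}$ denotes a number between $e^{-C\delta\ell}$ and $e^{C\delta\ell}$.

\begin{lemma}\label{l:scale}
There are $\sigma,h\in(0,1)$ and a complex neighborhood $\mathcal V$ of $(v_*,E_*)$ such that, for all large $n$:
\begin{enumerate}
\item[(i)] $\|A_n(x)\|\leqslant e^{(L+\delta)n}$ for $|\Im x|\leqslant h$ and all parameters in $\mathcal V$.
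\end{enumerate}
For real parameters in $\mathcal V$:
\begin{enumerate}
\item[(ii)] $a_n$ has at most $(2k+\delta)n$ zeros in $|\Im x|\leqslant h$;
\item[(iii)] $|a_n(x)|\geqslant e^{(L-\delta)n}$ if $|\Im x|\leqslant1/n$ and $x$ is at distance at least $\exp(-n^{\sigma/2})$ from these zeros;
\item[(iv)] $\int_\T|\Im(a_n'/a_n)|+|\Im(c_n'/c_n)|\,dx\leqslant Cn$. The bound for $a_n$ holds for every $n\geqslant1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $h_0$ so that $L(E_*;y)=L+2\pi k|y|$ for $|y|\leqslant h_0$, and take $\delta'\ll h\ll\delta h_0$. The uniform subadditive bound \cite{Fu97} and submultiplicativity give
\[
\log\|A_n(x+iy)\|\leqslant n(L+2\pi k|y|+\delta'),\qquad|y|\leqslant h_0,
\]
on a neighborhood of $(v_*,E_*)$. This proves (i).

The function $I(y)=\int\log|a_n(x+iy)|\,dx$ is convex. By continuity of the exponent \cite{BJ02,Av15}, $I(0)\geqslant n(L-\delta')-1$. Convexity then gives $I(\pm h)\geqslant n(L-2\pi kh-4\delta')$. Hence the one-sided slopes at $\pm h$ have modulus at most $n(2\pi k(h_0+h)+5\delta')/(h_0-h)$. Jensen's formula gives (ii).

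Put $L_n=\frac1n\int_\T\log\|A_n\|\geqslant L-\delta'$. By \cite[\S\S1--2]{BG00}, there is $\sigma>0$ such that $\log\|A_n\|\leqslant nL_n+Cn^{1-\sigma}$ on $\T$, and $\log\|A_n\|\geqslant nL_n-n^{1-\sigma}$ outside a set of measure $e^{-n^\sigma}$. These estimates are uniform on bounded sets of real parameters. The three lines theorem extends the upper bound to $|\Im x|\leqslant10/n$. Take a real point within $2/n$ of $x$ at which the lower bound holds. The disc of radius $4/n$ about it contains $O(n^{1-\sigma})$ zeros of $a_n$. Dividing out these zeros and using Harnack's inequality gives $\log|a_n(x)|\geqslant nL_n-Cn^{1-\sigma/2}$. This proves (iii).

Finally, $f=a_n$ and $f=c_n$ are bounded by $e^{Cn}$ on a fixed strip and have modulus at least one at some real point. Locally near $\T$ we therefore have $f'/f=\sum(x-\zeta)^{-1}+O(n)$, with $O(n)$ zeros $\zeta$. Each zero contributes at most $\pi$ in (iv).
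\end{proof}

\section{Cells and resonance counting}

\subsection{Cells}
Take large scales $N,\ell$, and define $T,R$, by
\begin{equation}\label{e:scales}
N^{20}\leqslant\ell\leqslant\exp(N^{\sigma/8}),\qquad T=\ell^{9/4},\qquad R=\exp(-N^{\sigma/2}).
\end{equation}
Fix a real parameter close to $(v_*,E_*)$, called the \emph{center}. A parameter within $e^{-N}$ of the center is \emph{nearby}. Unless stated otherwise, the results of this section hold for all nearby parameters. All site intervals lie in $[-T,T]$.

Let $\mathcal Z$ be the set of zeros of $a_n$, $N\leqslant n\leqslant2N$, in $|\Im x|\leqslant h$, computed at the center. Then $\#\mathcal Z\leqslant CN^2$. Choose $y_0\in[R,CN^2R]$ at distance at least $R$ from every $|\Im z|$, $z\in\mathcal Z$. Put
\[
\Bad(M)=\bigcup_{z\in\mathcal Z,\ |p|\leqslant M}\bigl(\Re z-p\alpha+(-R,R)\bigr),\qquad\Bad=\Bad(2T).
\]
By the Diophantine condition, an arc of length $R^{1/5}$ contains at most one point $p\alpha$ with $|p|\leqslant10T$. Thus the components of $\Bad(3T)$ have length at most $CN^2R$.

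A \emph{cell} is a closed arc $J$ of length at most $R^{1/2}$ with endpoints outside $\Bad$. Write $\widehat J=J+i[-y_0,y_0]$. A cell is \emph{movable} if its endpoints lie outside $\Bad(3T)$; then $J+j\alpha$ is a cell for $|j|\leqslant T$. The closure of each component of $\Bad$ is a cell. The $R$-neighborhood of any point lies in a movable cell.

Set $\beta_q^+=\beta_{[q,q+N)}$, $\gamma_q^-=\gamma_{[q-N,q)}$ and $\kappa_q=1+\beta_q^+\gamma_q^-$.

\begin{lemma}\label{l:AP}
Let $x\in\partial\widehat J$ for a cell $J$, or let $x\in\T\setminus\Bad$. If $\Lambda=[p,q)$ and $\Lambda'=[q,s)$ have length at least $N$, then
\begin{gather}
|a_\Lambda|\geqslant e^{(L-C\delta)|\Lambda|},\qquad|\beta_\Lambda-\beta_p^+|+|\gamma_\Lambda-\gamma_q^-|\leqslant e^{-LN},\label{e:AP1}\\
a_{\Lambda\Lambda'}=a_\Lambda a_{\Lambda'}\kappa_q\bigl(1+O(e^{-LN/2})\bigr),\qquad|\kappa_q|=e^{\pm C\delta N}.\label{e:AP2}
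\end{gather}
\end{lemma}

\begin{proof}
Call an interval of length between $N$ and $2N$ a block. At the center, Lemma~\ref{l:scale}(iii) applies to every block. By Lemma~\ref{l:scale}(i) and Cauchy's estimate in the parameter, $|a|\geqslant e^{(L-2\delta)n}$ on a block of length $n$ for all nearby parameters. Now \eqref{e:mult} gives the bound on $\kappa_q$. It also gives \eqref{e:AP1} for blocks, with error $e^{-(2L-C\delta)N}$.

Suppose that $\gamma_\Lambda$ is within $e^{-LN}$ of $\gamma_q^-$, and append a block $\Lambda'$. The first identity in \eqref{e:mult} gives \eqref{e:AP2}. The second gives $|\gamma_{\Lambda\Lambda'}-\gamma_{\Lambda'}|\leqslant e^{-(2L-C\delta)N}$. Induction proves the bounds on $a_\Lambda$ and $\gamma_\Lambda$. Adding blocks on the left proves the bound on $\beta_\Lambda$. Then \eqref{e:AP2} follows for general $\Lambda'$ from \eqref{e:mult}.
\end{proof}

A site $q$ is \emph{clear} for $J$ if no point $\Re z-p\alpha$, with $z\in\mathcal Z$ and $|p-q|\leqslant2N$, lies within $R^{1/4}$ of $J$. At most $CN^3$ sites are not clear.

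Consider a block starting within $2N$ of a clear site. On a disc of radius $R^{1/4}/2$ centered on $J$, both $|a|$ and $|d|$ exceed $e^{(L-2\delta)N}$. Since $bc=ad-1$, all four entries are zero-free there, with logarithms of their moduli bounded by $CN$. The gradient estimate for harmonic functions gives
\begin{equation}\label{e:const}
\beta_q^+,\ \gamma_q^-,\ \kappa_q\ \text{ are constant on $\widehat J$ up to a factor }1+O(R^{1/5})\qquad(q\text{ clear}).
\end{equation}
The constant does not depend on the nearby parameter.

\subsection{Zero counts}
For $|\Lambda|\geqslant N$, let $\nu_J(\Lambda)$ be the number of zeros of $a_\Lambda$ in $\widehat J$. By \eqref{e:AP1}, it is the same for all nearby parameters. By \eqref{e:AP2}, \eqref{e:const} and the argument principle,
\begin{equation}\label{e:add}
\nu_J(\Lambda\Lambda')=\nu_J(\Lambda)+\nu_J(\Lambda')\qquad\text{if the junction is clear}.
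\end{equation}
If $\nu_J(\Lambda)\leqslant2k$ and $\zeta_i$ are the zeros, then
\begin{equation}\label{e:zeros}
|a_\Lambda(x)|=e^{(L\pm C\delta)|\Lambda|}\prod_i|x-\zeta_i|,\qquad x\in\widehat J.
\end{equation}
The lower bound is the minimum principle on $\widehat J$. The upper bound is the maximum principle on a disc of radius $h/2$. If $\nu_J(\Lambda)=0$ and the ends of $\Lambda$ are clear, then \eqref{e:AP1} holds throughout $\widehat J$.

We also need a real version of $a_\Lambda$. At the center and at one point of $J$, let $e_p^+$ be the most expanded unit vector of $A_{[p,p+N)}$. Let $e_q^-$ be a unit vector on the long axis of $A_{[q-N,q)}$. For $\Lambda=[p,q)$ with clear ends, put
\[
F_\Lambda(x)=(e_q^-)^{\mathsf T}A_\Lambda(x)e_p^+ .
\]
With $z=e_p^+$ and $Z=e_q^-$ regarded as complex numbers,
\[
F_\Lambda=\tfrac12a_\Lambda z\bar Z\,(1+\beta_\Lambda\bar z/z)(1+\gamma_\Lambda Z/\bar Z)+\frac{\bar zZ}{2a_\Lambda}.
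\]
Hence $F_\Lambda=2z\bar Za_\Lambda(1+o(1))$ on $\partial\widehat J$. So $F_\Lambda$ has $\nu_J(\Lambda)$ zeros in $\widehat J$ and satisfies \eqref{e:zeros} with its own zeros. For real parameters, these zeros are symmetric about the real axis.

\begin{lemma}\label{l:cap}
Let $N^{10}\leqslant M\leqslant T/2$. Let $J_1,\dots,J_s$ be cells such that the arcs $J_i+j\alpha$, $|j|\leqslant M$, have pairwise disjoint interiors. Let $\Lambda_i\subset[-M/10k,M/10k]$ have ends that are clear for $J_i$. Then $\sum_i\nu_{J_i}(\Lambda_i)\leqslant2k$.
\end{lemma}

\begin{proof}
Put $B=[-M,M)$. For $|j|\leqslant M-M/10k-N-1$, \eqref{e:add} gives $\nu_{J_i}(B+j)\geqslant\nu_{J_i}(\Lambda_i)$. The zeros of $a_{B+j}$ in $\widehat J_i$ correspond to zeros of $a_B$ in $\widehat J_i+j\alpha$. By Lemma~\ref{l:scale}(ii),
\[
\sum_i\nu_{J_i}(\Lambda_i)\leqslant\frac{2k+\delta}{1-1/10k-o(1)}<2k+1.\qedhere
\]
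\end{proof}

Given a cell $J$, move the ends of the window $[-2\ell^2,2\ell^2]$ to the nearest clear sites. Cut the window at clear sites into intervals of length between $N$ and $N^4$. The intervals with $\nu_J>0$ are the \emph{resonances} of $J$. By Lemma~\ref{l:cap}, they carry at most $2k$ zeros in total. The complementary intervals are the \emph{stretches}. A movable cell is \emph{saturated} if its resonances carry $2k$ zeros and lie in $[-\ell^{3/2},\ell^{3/2}]$.

Suppose that a phase $x\in J$ has a solution peaked at $p$, where $|p|\leqslant\ell^2$. Take an interval with clear ends that extends between $N^4$ and $2N^4$ sites on each side of $p$. By \eqref{e:peak} and \eqref{e:zeros}, it carries a zero. Thus
\begin{equation}\label{e:near}
p\text{ lies within }N^5\text{ of a resonance of }J.
\end{equation}

\begin{lemma}\label{l:sat}
Let $J_0$ be saturated. Let $\mathcal J$ consist of the cells $J_0+j\alpha$, $|j|\leqslant\ell^2$, and the closures of those components of $\Bad$ that lie in none of them.
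\begin{enumerate}
\item[(i)] The cells of $\mathcal J$ cover $\Bad$ and have disjoint interiors. If $J\in\mathcal J$ is not one of the translates, then $\nu_J(\Lambda)=0$ for every $\Lambda\subset[-\ell^{7/4},\ell^{7/4}]$ with clear ends.
\item[(ii)] If the energy of a nearby real parameter lies in its spectrum, then some $x\in J_0$ has a solution peaked within $N^5$ of a resonance of $J_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The endpoints of the translates lie outside $\Bad$. So a component of $\Bad$ either lies in a translate or misses all of them. Lemma~\ref{l:cap}, applied to $J_0$ and $J$ with $M=\ell^2/2$, completes (i).

For (ii), take a phase with a solution peaked at $0$. By \eqref{e:peak} and \eqref{e:AP1}, it lies in $\Bad$. By (i) and \eqref{e:near}, it lies in some $J_0+j\alpha$. Translate back and apply \eqref{e:near} again.
\end{proof}

\subsection{Singular frames}
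Let $\Lambda=S_-BS_+$, where all four ends are clear and $\nu_J(S_\pm)=0$. For real parameters and $x\in J$, write
\[
A_{S_\pm}=O_\pm\operatorname{diag}(\mu_\pm,\mu_\pm^{-1})O_\pm',\qquad\mathcal R=O_+'A_BO_-,
\]
with $O_\pm,O_\pm'\in\mathrm{SO}(2)$ and $\mu_\pm=e^{(L\pm C\delta)|S_\pm|}$. By \eqref{e:AP1} and \eqref{e:const}, we may choose signs so that $O_-'e^+$ and $O_+^{-1}e^-$ both equal $(1,0)^{\mathsf T}+o(1)$. Here $e^\pm$ are the vectors defining $F_\Lambda$. Therefore
\begin{equation}\label{e:frame}
F_\Lambda=\mu_-\mu_+\Bigl((1+o(1))\mathcal R_{11}+O\bigl(\|A_B\|\min(\mu_-,\mu_+)^{-2}\bigr)\Bigr).
\end{equation}

\section{Heights and the gap label}

Consider a nearby real parameter with $E\in G_m$ and $\dist(E,\Sigma)\geqslant g$. Let $C_0$ exceed the constant in \eqref{e:AP1} and \eqref{e:zeros} by one, and put
\[
\ell_g=\Bigl\lceil\frac{\log(1/g)}{L-C_0\delta}\Bigr\rceil,\qquad\ell'=\max(\ell_g,N^2).
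\]
In this section we assume that $\ell_g\leqslant\ell^{3/2}$. For a cell $J$ and $|p|\leqslant T/2$, let $\pi H_J(p)$ be the increment of $\arg u(x+p\alpha)$ as $x$ runs through $J$.

\begin{proposition}\label{p:height}
The following statements hold.
\begin{enumerate}
\item[(i)] $|H_J(q)-H_J(p)|\leqslant C|q-p|+1$.
\item[(ii)] If $p$ is clear, then $H_J(p)=\eta_J(p)+O(R^{1/5})$ with $\eta_J(p)\in\Z$.
\item[(iii)] Let $\Lambda=[p,q)$ have clear ends and length at least $N$. Then $\eta_J(q)-\eta_J(p)$ is the signed number of times that $A_\Lambda(x)e_p^+$ crosses the line $(e_q^-)^\perp$, for $x\in J$. Its modulus is at most $\nu_J(\Lambda)$, and it has the parity of $\nu_J(\Lambda)$.
\item[(iv)] If in addition $\nu_J(\Lambda)=0$ and $|\Lambda|\geqslant\ell'$, then $\eta_J(q)=0$.
\item[(v)] If at most $T^2$ cells with disjoint interiors cover $\Bad$, then
\[
\pm m=\sum_JH_J(p)+O(N),
\]
with a sign independent of $p$.
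\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from \eqref{e:arg} and Lemma~\ref{l:scale}(iv).

If $|\Lambda|\geqslant\ell'$ and $|a_\Lambda|\geqslant e^{(L-C\delta)|\Lambda|}$, the angle in \eqref{e:lock} is at most $Ce^{-\delta N^2}$. Together with \eqref{e:AP1}, this gives
\begin{equation}\label{e:u}
\frac{\bar u}{u}(x+q\alpha)=\gamma_q^-(x)+O(e^{-LN})
\end{equation}
for every $x\in\T\setminus\Bad$, and in particular at the endpoints of a cell. Under the hypotheses of (iv), it holds for all $x\in J$. By \eqref{e:const}, this proves (ii) and (iv).

For (v), the total increment of $\arg u$ is $\pm\pi m$. On the arcs between the cells, \eqref{e:u} and Lemma~\ref{l:scale}(iv) bound the total increment by $CN+CT^2e^{-LN}$.

For (iii), apply \eqref{e:arg} with $z=u(x+p\alpha)$. At both endpoints of $J$, the last factor equals $\kappa_p(1+o(1))$, by \eqref{e:u} and \eqref{e:AP1}. Its real part is positive on $J$. Thus the increment of its argument is $o(1)$, by \eqref{e:const}. So $\pi(H_J(q)-H_J(p))$ equals the increment of $\arg a_\Lambda$ up to $o(1)$.

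Next take $z=e_p^+$. The last factor now equals $2+o(1)$ at the endpoints. Hence $\arg(A_\Lambda e_p^+)$ has the same increment up to $o(1)$. At the endpoints this vector is nearly parallel to $e_q^-$, so its increment counts the crossings of $(e_q^-)^\perp$. The crossings are the sign changes of $F_\Lambda$. The nonreal zeros of $F_\Lambda$ come in conjugate pairs, which gives the last assertion.
\end{proof}

Each stretch now has a \emph{height}, the common value of $\eta_J$ at its ends. A stretch of length at least $\ell'$ has height zero, and the window contains such a stretch. Across a resonance, the height changes by at most the number of zeros. Hence all heights have modulus at most $2k$. By \eqref{e:add}, a clear site of a stretch, at distance at least $N$ from its ends, has $\eta_J$ equal to the height. We conclude that
\begin{equation}\label{e:profile}
\begin{gathered}
H_J(p)=(\text{height of the stretch containing }p)+O(R^{1/5})\\
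\text{at all but $CN^4$ sites of the window, and }|H_J(p)|\leqslant CN^4\text{ at every site of it.}
\end{gathered}
\end{equation}

\begin{proposition}\label{p:label}
If $J_0$ is saturated, then
\[
\pm m=\sum_S(\text{height of }S)\,|S|+O(N^9),
\]
where $S$ runs over the stretches of $J_0$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{p:height}(v) at $p=0$ to the family $\mathcal J$ of Lemma~\ref{l:sat}. Since $H_{J_0+j\alpha}(0)=H_{J_0}(j)$, the translates contribute the stated sum up to $O(N^8)$, by \eqref{e:profile}. The two outer stretches are long and have height zero.

Any other cell of $\mathcal J$ has $\eta_J=0$ at the clear sites near $0$, by Lemma~\ref{l:sat}(i) and Proposition~\ref{p:height}(iv). It contributes $O(R^{1/5})$ if $0$ is clear, and $O(N^4)$ otherwise. The site $0$ fails to be clear only for cells within $R^{1/4}$ of one of $CN^3$ points. Each such point is close to at most $CN^2$ components of $\Bad$. The total error is $O(N^9)$.
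\end{proof}

\subsection*{Proof of Theorem~\ref{t:upper}}
Take $v_*=v$, and let $G_m$ be a gap of the sequence with large index. Choose its midpoint as the center, and put
\begin{equation}\label{e:choice}
g=|G_m|/2,\qquad\ell=\ell_g,\qquad N=\lfloor\ell^{1/20}\rfloor .
\end{equation}
Then $\ell'=\ell$. Use the closures of the components of $\Bad$ as cells. There are at most $CN^2T$ of them. Put $n=\ell^2$ and $M=(10k+10)\ell$.

For each cell $J$, both $[-M,0]$ and $[n,n+M]$ contain more than $\ell$ consecutive sites of a stretch. These two stretches have height zero. Let $\nu_J\leqslant2k$ be the number of zeros in the resonances between them. By \eqref{e:add} and Lemma~\ref{l:scale}(ii),
\[
\sum_J\nu_J\leqslant\sum_J\nu_J\bigl([-2M,n+2M)\bigr)\leqslant(2k+\delta)(n+4M).
\]
Consider an intermediate stretch with $c$ of these zeros on its left. Its height has modulus at most $\min(c,\nu_J-c)$, and different stretches have different values of $c$. If the height is nonzero, the length is less than $\ell$. Since $\sum_{c=0}^{\nu}\min(c,\nu-c)\leqslant\nu^2/4$, \eqref{e:profile} gives
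\[
\sum_{0\leqslant p<n}|H_J(p)|\leqslant\frac{\ell\nu_J^2}4+CN^8\leqslant\frac{k\ell}2\,\nu_J+CN^8 .
\]
Now sum Proposition~\ref{p:height}(v) over $0\leqslant p<n$:
\[
n|m|\leqslant\frac{k\ell}2(2k+\delta)(n+4M)+CN^{10}T+CNn .
\]
The last two terms are $o(n\ell)$. Hence $|m|\leqslant(k^2+C\delta)\ell$. Since $\delta$ is arbitrary, the theorem follows from the definition of $\ell_g$.\qed

\subsection*{Proof of Corollary~\ref{c:all}}
Otherwise there are gaps $G_{m_j}\to E_*$ with $\log|G_{m_j}|/|m_j|\to0$. Theorem~\ref{t:upper} gives $L(E_*)=0$, which settles the first case. For typical $v$, the energy $E_*$ and all spectral energies near it are then subcritical \cite{Av15}. For such $v$, the gaps with a subcritical endpoint decay exponentially \cite[Theorem~1.4(1)]{LYZZ}. This is a contradiction.\qed

\section{Acceleration one}

\subsection*{Proof of Theorem~\ref{t:one}}
Here $k=1$. Write $G_m=(E_-,E_+)$, let $E$ be its midpoint, and use the scales \eqref{e:choice}. Both edges are nearby parameters, and $g\geqslant e^{-L\ell}$.

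\medskip\noindent\textbf{Step 1. The resonances.}
At $E_+$, some phase has a solution peaked at $0$. Let $J_0$ be a movable cell containing it. By \eqref{e:near}, $J_0$ has a resonance within $N^5$ of $0$.

If this resonance carries one zero, the height at $E$ jumps by $\pm1$ across it. One adjacent stretch then has nonzero height, so it is shorter than $\ell$ and ends at a second resonance. In either case $J_0$ is saturated. Let $B=[p,q)$ be the smallest interval containing its resonances, and put $d=|B|$. By Proposition~\ref{p:label},
\begin{equation}\label{e:d}
d\leqslant\ell+CN^4,\qquad d\leqslant|m|+CN^9 .
\end{equation}
Adjoin intervals $S_\pm$ with clear ends and lengths in $[10\ell,10\ell+N^4]$. Put $\Lambda=S_-BS_+$.

\medskip\noindent\textbf{Step 2. The two edges make $F_\Lambda$ small.}
For $|E'-E|<e^{-N}$, let $P(x,E')$ be the monic quadratic whose roots are the zeros of $F_\Lambda$ in $\widehat J_0$. Its discriminant $\Delta(E')$ is holomorphic, bounded by one, and real for real $E'$.

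By Lemma~\ref{l:sat}(ii) and \eqref{e:peak}, at each edge there is $x\in J_0$ with $|F_\Lambda(x)|\leqslant2e^{12(L+\delta)\ell}$. By \eqref{e:zeros}, $|P(x,E_\pm)|\leqslant e^{-7L\ell}\leqslant g^2$. Since $P\geqslant-\Delta/4$ on the real axis, $\Delta(E_\pm)\geqslant-4g^2$. Cauchy's estimate for $\Delta''$ now gives $\Delta(E)\geqslant-Cg^2e^{2N}$.

Let $x\in J_0$ be the real part of a root of $P(\cdot,E)$. Then $|P(x,E)|\leqslant Cg^2e^{2N}$, and so
\begin{equation}\label{e:small}
|F_\Lambda(x,E)|\leqslant g^2e^{(L+C\delta)|\Lambda|}.
\end{equation}

\medskip\noindent\textbf{Step 3. The gap makes $F_\Lambda$ large.}
Let $U$ and $V$ be the solutions that are square summable at $-\infty$ and $+\infty$, normalized by $|\vec U_p|=|\vec V_q|=1$. Let $\mathcal W$ be their Wronskian. For $i\leqslant j$, the Green function has modulus $|U_iV_j/\mathcal W|$, which is at most $1/g$. Thus $|\mathcal W|\geqslant g/2$.

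By \eqref{e:lock} and its counterpart for $V$,
\[
|\mathcal R_{11}|=|\mathcal W|+O\bigl(\|A_B\|/(g\min\mu_\pm)\bigr).
\]
This error, and the error in \eqref{e:frame}, are $o(g)$. Hence $|F_\Lambda(x,E)|\geqslant ge^{(L-C\delta)(|\Lambda|-d)}$.

Comparison with \eqref{e:small} gives $g\geqslant e^{-Ld-C\delta\ell}$. By the definition of $\ell_g$ and \eqref{e:d}, we obtain $\ell\leqslant|m|+C\delta\ell$. Thus $-\log|G_m|\leqslant(L+C\delta)|m|$. Theorem~\ref{t:upper} gives the reverse inequality.\qed

\section{Prescribed chains}

\subsection{Base points}
\begin{definition}
A real parameter $(v,E)$ with positive exponent and acceleration $k$ is a \emph{base point} if there are phases $\theta_1,\dots,\theta_{2k}$ and normalized real $\psi_a\in\ell^2(\Z)$ with $H_{v,\theta_a}\psi_a=E\psi_a$, such that:
\begin{enumerate}
\item[(i)] $\|\theta_a-\theta_b-j\alpha\|_\T\geqslant c(1+|j|)^{-2}$ for $a\ne b$, all $j\in\Z$ and some $c>0$;
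\item[(ii)] of the slopes $s_a=\sum_j\psi_a(j)^2v'(\theta_a+j\alpha)$, exactly $k$ are positive and $k$ are negative.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:base}
Every neighborhood of $v_0=2\lambda\cos(2\pi kx)$ contains a nonempty open set $\mathcal U$ such that each $v\in\mathcal U$ has a base point, and has $L>0$ and $\omega\leqslant k$ on its spectrum.
\end{lemma}

\begin{proof}
The last two properties hold near $v_0$, by continuity of $L$ and upper semicontinuity of $\omega$ \cite{Av15}.

We use \cite[Theorem~1.4(i) and Proposition~5.2]{LWWZ}, on an interval $I$ to the right of all the thresholds $\xi_1<\dots<\xi_k$ defined there. These results give the following, for $W$ in an open set and every small $\varepsilon>0$. There is a compact set $X\subset I$ of positive measure such that, for $\xi\in X$, the potential $v=v_0+\varepsilon W$ has acceleration $k$ at $E=\sup\Sigma_{v_0}-\varepsilon\xi$. At this energy, the $k$-step slow cocycle of the dual equation
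\[
\sum_j\widehat v_jY_{n+j}+2\cos(2\pi(x+n\alpha))Y_n=EY_n
\]
is analytically conjugate to a constant $C(\xi)$ with simple eigenvalues $e^{i\vartheta_a}$ on the unit circle. In the Lipschitz norm on $X$, the matrix $\varepsilon^{-1/2}\log C(\xi)$ is $O(\sqrt\varepsilon)$-close to a smooth family with eigenvalues $\pm ic\sqrt{\xi-\xi_j}$, where $c>0$.

Fix a small $\varepsilon$, and let $\mathcal U$ be the resulting open set of potentials. The functions $\vartheta_a$ and $\vartheta_a-\vartheta_b$, $a\ne b$, are monotone and bi-Lipschitz on $X$. Exactly $k$ of the $\vartheta_a$ are increasing.

Each eigenvector of $C(\xi)$ gives a nonzero analytic solution with $Y_{n+k}(x)=e^{i\vartheta_a}Y_n(x+k\alpha)$. The map $Y_n(x)\mapsto Y_{n+1}(x-\alpha)$ preserves solutions, and its $k$-th power multiplies this one by $e^{i\vartheta_a}$. So it has an eigenvector $Y_n(x)=e^{2\pi in\theta_a}Y_0(x+n\alpha)$, with $2\pi k\theta_a\equiv\vartheta_a$. The Fourier coefficients of $Y_0$ form an eigenfunction $\psi_a$ of $H_{v,\theta_a}$. Eigenvalues are simple, so we may take it real.

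By the Borel--Cantelli lemma, (i) holds for almost every $\xi\in X$. Restrict to an uncountable set of such $\xi$ on which each $2\pi k\theta_a-\vartheta_a$ is constant. By separability, this set contains a point $\xi$ and a sequence $\xi'\to\xi$, $\xi'\ne\xi$, along which every $\psi_a'$ tends to $\psi_a$ in $\ell^2$. The identity
\[
(E'-E)\langle\psi_a',\psi_a\rangle=\langle\psi_a',(H_{v,\theta_a'}-H_{v,\theta_a})\psi_a\rangle
\]
gives $s_a=\lim(E'-E)/(\theta'_a-\theta_a)$. This proves (ii).
\end{proof}

From now on, $(v_*,E_*)=(v,E)$ is a base point. The measures $\sum_j\psi_a(j)^2\delta_{\theta_a+j\alpha}$ are carried by distinct orbits, so they are linearly independent. Choose real trigonometric polynomials $W_b$ with
\[
\sum_j\psi_a(j)^2W_b(\theta_a+j\alpha)=-s_a\delta_{ab},
\]
and put $v_t=v+\sum_bt_bW_b$.

\subsection{Tuning the relative phases}
A \emph{chain} consists of a saturated cell $J_0$ and consecutive intervals $S_0,B_1,S_1,\dots,B_{2k},S_{2k}$ with clear ends, such that
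\[
\nu_{J_0}(B_i)=1,\qquad\nu_{J_0}(S_i)=0,\qquad|B_i|\leqslant\delta\ell .
\]
For nearby real parameters, $F_{S_{i-1}B_iS_i}$ has a single zero $\xi_i$ in $\widehat J_0$, which is real and simple. Let $\epsilon_i=\pm1$ be the direction of the corresponding crossing in Proposition~\ref{p:height}(iii). It is the same for all nearby real parameters. In a gap, it is the jump of the height across $B_i$.

\begin{proposition}\label{p:tune}
Prescribe numbers $w_0,\dots,w_{2k}\in[1,6k]$ and a sequence of $k$ plus signs and $k$ minus signs. There are arbitrarily large scales \eqref{e:scales} and arbitrarily small real $t$ with the following property. The parameter $(v_t,E)$ is within $Ce^{-2N}$ of a center for which there is a chain with $|S_i|=w_i\ell+O(\delta\ell)$. The $\epsilon_i$ are the prescribed signs, up to a common factor $\pm1$, and at $(v_t,E)$
\[
\xi_1=\dots=\xi_{2k}.
\]
\end{proposition}

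\begin{proof}
We use two pairs of scales. Let $N_1$ be large, and put
\[
\rho=e^{-N_1},\qquad N=\lceil N_1^{16/\sigma}\rceil,\qquad n=N^5,\qquad\ell=\lceil\rho^{-4\tau_0}\rceil .
\]
Both $(N_1,n)$ and $(N,\ell)$ satisfy \eqref{e:scales}.

We first record a variation formula. At a real zero of any $F_\Lambda$, let $\varphi$ be the solution starting from $e^+$. It ends on $(e^-)^\perp$. Differentiating the transfer matrices shows that any variation of $F_\Lambda$ is a fixed nonzero multiple of $\sum_{j\in\Lambda}\varphi_j^2$ times the variation of $E-v_t(x+j\alpha)$. At a simple zero $\xi$, we obtain
\begin{equation}\label{e:HF}
\partial_{t_b}\xi=-\frac{\sum\varphi_j^2W_b(\xi+j\alpha)}{\sum\varphi_j^2v_t'(\xi+j\alpha)},\qquad
\partial_E\xi=\frac{\sum\varphi_j^2}{\sum\varphi_j^2v_t'(\xi+j\alpha)}.
\end{equation}
The direction of the crossing is $\sgn\partial_E\xi$, up to a universal sign.

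\medskip\noindent\textbf{Step 1. Independent motion of the phases.}
Use the scales $(N_1,n)$, with center $(v,E)$, and choose cells $J_a\ni\theta_a$. By \eqref{e:peak} applied to $\psi_a$, an interval with clear ends $\pm\sqrt n+O(N_1^4)$ carries a zero for $J_a$. The translates of the $J_a$ are disjoint, by the separation of the phases. By Lemma~\ref{l:cap}, this is the only zero in an interval $\Lambda_a$ with clear ends $\pm n+O(N_1^4)$. Let $\xi_a^0(t,E')$ be the zero of $F_{\Lambda_a}$. It is holomorphic for $|t|,|E'-E|<c\rho$. By \eqref{e:peak} and \eqref{e:zeros},
\[
|\xi_a^0(0,E)-\theta_a|\leqslant e^{-(L-C\delta)n}.
\]

For real parameters, normalize the corresponding solution by $|\vec\varphi_0|=1$. The two outer parts of $\Lambda_a$ carry no zeros. So $\varphi$ grows by a factor at least $e^{(L-C\delta)n}$ from either end to the origin. Lemma~\ref{l:scale}(i) and \eqref{e:peak} give
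\begin{equation}\label{e:decay}
|\varphi_j|\leqslant e^{C\delta n-L|j|}\quad(j\in\Lambda_a),\qquad\|A_{\Lambda_a}(\xi_a^0)\|\leqslant e^{(L+C\delta)n}.
\end{equation}

At the center, consider the inverse transfer matrix over the left half of $\Lambda_a$, at the phase $\xi_a^0$. It has norm at least $e^{(L-C\delta)n}$. It maps both $\vec\varphi_0$ and $\vec\psi_a(0)$ to vectors of norm at most $e^{C\delta n}$. Hence their directions differ by at most $e^{-(L-C\delta)n}$. Propagate this estimate for $|j|\leqslant n/3$, and use \eqref{e:decay} beyond. After normalization, $\varphi\to\pm\psi_a$ in $\ell^2$ as $N_1\to\infty$.

By \eqref{e:HF} and Cauchy's estimate for the second derivatives,
\begin{equation}\label{e:jac}
\partial_{t_b}\xi_a^0=\delta_{ab}+o(1),\qquad\partial_E\xi_a^0=s_a^{-1}+o(1),\qquad|t|,|E'-E|\leqslant\rho^{5/2}.
\end{equation}

\medskip\noindent\textbf{Step 2. Placing the phases on one orbit.}
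Order the modes as $a_1,\dots,a_{2k}$ so that their slopes have the prescribed signs. By the Diophantine condition, any $\delta\ell$ consecutive multiples of $\alpha$ are $\rho^3$-dense. Put $x_0=\theta_{a_1}$ and $q_1=0$. Choose integers $q_i$ with
\[
q_{i+1}-q_i=w_i\ell+O(\delta\ell),\qquad\|x_0+q_i\alpha-\theta_{a_i}\|_\T\leqslant\rho^3 .
\]
By \eqref{e:jac}, there is a real $t'=O(\rho^3)$ with $\xi^0_{a_i}(t',E)=x_0+q_i\alpha$ for all $i$.

Now use the scales $(N,\ell)$, with center $(v_{t'},E)$. Let $J_0$ be a movable cell containing the $R$-neighborhood of $x_0$. Extend $q_i+\Lambda_{a_i}$ by at most $N^4$ sites on each side to an interval $B_i$ with clear ends.

For real $|t-t'|,|E'-E|\leqslant e^{-2N}$, the point $x_i=\xi^0_{a_i}(t,E')-q_i\alpha$ lies in $J_0$. By \eqref{e:decay},
\begin{equation}\label{e:deficit}
\|A_{B_i}(x_i)\|\leqslant e^{(L+C\delta)n},\qquad|B_i|=2n+o(n).
\end{equation}
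Thus each $B_i$ carries a zero. By Lemma~\ref{l:cap}, each carries exactly one, and the window contains no others. Adding the intermediate intervals and two outer intervals of the prescribed lengths gives a chain.

\medskip\noindent\textbf{Step 3. Exact tuning.}
The function $f=F_{S_{i-1}B_iS_i}/(a_{S_{i-1}}a_{S_i})$ is holomorphic on $\widehat J_0$, with the single zero $\xi_i$. By \eqref{e:AP2}, $|f|\geqslant e^{(L-C\delta)|B_i|}$ on the boundary. Hence $|f(x)|\geqslant e^{(L-C\delta)|B_i|}|x-\xi_i|$ inside. For real $x$, we also have $|f|\leqslant4\|A_{B_i}\|$. By \eqref{e:deficit},
\[
|\xi_i(t,E')-x_i(t,E')|\leqslant e^{-Ln/2}=o(e^{-2N}).
\]
By \eqref{e:jac} and Brouwer's theorem, there is a real $t$ with $|t-t'|\leqslant e^{-2N}$ and $\xi_i(t,E)=x_0$ for all $i$.

Finally, $\xi_i$ is strictly monotone in $E'$, by \eqref{e:HF}. The last estimate shows that it moves in the same direction as $x_i$. Thus $\sgn\partial_E\xi_i=\sgn s_{a_i}$, which gives the signs $\epsilon_i$.
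\end{proof}

\subsection{The chain determinant}
Take a chain from Proposition~\ref{p:tune} with $w_0=w_{2k}=6k$, and write $x_0$ for the common zero. Let $|E'-E|\leqslant g_0\leqslant e^{-L\ell}$ with $E'$ real. Cauchy's estimate gives $|\xi_i(E')-x_0|\leqslant Ce^Ng_0$.

For $x\in J_0$, take a singular value decomposition of each $A_{S_i}$, with norm $\mu_i$. Let $\mathcal R^i$ be the matrix of $A_{B_i}$ in these frames. Its entries are bounded by $e^{C\delta\ell}$. For the union $\Lambda$ of all intervals of the chain, $\|A_\Lambda\|\geqslant\mu_0\cdots\mu_{2k}|\mathcal D|$, where
\begin{equation}\label{e:D}
\mathcal D=\sum_{\substack{\varsigma_1,\dots,\varsigma_{2k-1}\in\{1,2\}\\ \varsigma_0=\varsigma_{2k}=1}}\ \prod_{i=1}^{2k}\mathcal R^i_{\varsigma_i\varsigma_{i-1}}\prod_{i:\,\varsigma_i=2}\mu_i^{-2}.
\end{equation}

\begin{lemma}\label{l:crit}
If $|\mathcal D(x)|\geqslant e^{-5kL\ell}$ for all $x\in J_0$, then $E'$ is not in the spectrum of $v_t$.
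\end{lemma}

\begin{proof}
Let $D\ell$ be the length of $B_1S_1\cdots B_{2k}$. The hypothesis gives $\log\|A_\Lambda\|\geqslant(7k+D)L\ell-C\delta\ell$ on $J_0$. If $E'$ were in the spectrum, Lemma~\ref{l:sat}(ii) and \eqref{e:peak} would give $\log\|A_\Lambda\|\leqslant(6k+D)L\ell+C\delta\ell$ at some point of $J_0$.
\end{proof}

Put $X=x-x_0$. By \eqref{e:zeros} and \eqref{e:frame},
\[
|\mathcal R^i_{11}|=e^{\pm C\delta\ell}|X|+O(r_i),\qquad r_i=e^{C\delta\ell}\bigl(g_0+\mu_{i-1}^{-2}+\mu_i^{-2}\bigr).
\]
Fix a large constant $C_1$. If $|X|\geqslant e^{-C_1\delta\ell}$, the term $\prod_i\mathcal R^i_{11}$ dominates \eqref{e:D}, and the bound in Lemma~\ref{l:crit} holds. We may therefore assume that $|X|<e^{-C_1\delta\ell}$.

In this range $\mathcal R^i_{12}\mathcal R^i_{21}=-1+o(1)$. So these entries have opposite signs and moduli $e^{\pm C\delta\ell}$. Put $f_i=\mathcal R^i_{11}\sgn\mathcal R^i_{21}$. This does not depend on the signs chosen for the frames.

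Use the normalization of \eqref{e:frame} for $S_{i-1}B_iS_i$. At $x=\xi_i$, the image of $e^+$ is orthogonal to $e^-$. Its second coordinate in the last frame is $(1+o(1))(\mu_{i-1}/\mu_i)\mathcal R^i_{21}$. The crossing is therefore counterclockwise exactly when the derivative of $F_{S_{i-1}B_iS_i}$ and $\mathcal R^i_{21}$ have opposite signs. Consequently,
\begin{equation}\label{e:f}
f_i=-\epsilon_ic_iX+O(r_i),\qquad c_i=c_i(x)=e^{\pm C\delta\ell}.
\end{equation}

Let $\mathcal M$ run over the subsets of $\{1,\dots,2k-1\}$ without two consecutive elements. Say that $\mathcal M$ covers $i$ if it contains $i-1$ or $i$. The terms of \eqref{e:D} without two consecutive indices equal to $2$ add up, apart from an overall sign, to
\begin{equation}\label{e:match}
\sum_{\mathcal M}(-1)^{\#\mathcal M}\prod_{i\in\mathcal M}\tau_i^2\prod_{i\text{ not covered}}f_i,\qquad\tau_i=e^{-Lw_i\ell\pm C\delta\ell}.
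\end{equation}
Here $\tau_i^2=|\mathcal R^i_{21}\mathcal R^{i+1}_{12}|\mu_i^{-2}$.

\begin{proposition}\label{p:gaps}
Let $(v,E)$ be a base point, let $k\geqslant2$, and let $\varepsilon>0$ be small. For each of the following two properties, there are arbitrarily small $t$ for which $v_t$ has an arbitrarily short open gap $G_m\ni E$ with that property:
\begin{enumerate}
\item[(i)] $|m|>1/\varepsilon$ and $-\log|G_m|\leqslant(1+4k^3\varepsilon)L|m|/k^2$;
\item[(ii)] $-\log|G_m|\geqslant|m|/\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta\ll\varepsilon$.

\medskip\noindent\emph{The nested chain.}
Prescribe $k$ plus signs followed by $k$ minus signs. Put
\[
w_i=1+\varepsilon(i-k)^2\quad(1\leqslant i<2k),\qquad g_0=e^{-(1+3k^3\varepsilon)L\ell},\qquad Y=|X|+e^{-L\ell}.
\]
First omit the errors $r_i$ in \eqref{e:f}. Among the sets $\mathcal M$ with $s$ elements, $\sum_{i\in\mathcal M}(i-k)^2$ has the unique minimizer $\{k-s+1,k-s+3,\dots,k+s-1\}$. Its term in \eqref{e:match} exceeds each of the others by a factor at least $e^{2\varepsilon L\ell-C\delta\ell}$.

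This set leaves $k-s$ indices of each sign uncovered. Its term therefore has the sign $(-1)^s(-1)^{k-s}=(-1)^k$, whatever the value of $s$. There is no cancellation between different $s$. Keeping only $s=0$ and $s=k$, we find that the sum has modulus at least
\[
e^{-2k^3\varepsilon L\ell-C\delta\ell}\,Y^{2k}.
\]
Restoring the $r_i$ changes it by at most $e^{C\delta\ell}g_0Y^{2k-1}\leqslant e^{-3k^3\varepsilon L\ell+C\delta\ell}Y^{2k}$.

In the remaining terms of \eqref{e:D}, a run of $s\geqslant2$ indices equal to $2$ involves $s+1$ matrices. Its weight is at most $e^{-2sL\ell+C\delta\ell}\leqslant e^{-L\ell+C\delta\ell}Y^{s+1}$. These terms are negligible too.

By Lemma~\ref{l:crit}, $[E-g_0,E+g_0]$ lies in a gap $G_m$. The heights on $S_1,\dots,S_{2k-1}$ have one sign and moduli $\min(i,2k-i)$. Proposition~\ref{p:label} gives $|m|\geqslant(k^2-C\delta)\ell$. This proves (i).

\medskip\noindent\emph{The cancelling chain.}
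Prescribe the pair $(+,-)$ followed by $k-1$ pairs $(-,+)$. Put $w_1=k-1$, $w_i=1$ for the other odd $i$, and $w_i=3k$ for even $i$ with $0<i<2k$. Take $g_0=e^{-2kL\ell}$.

The terms of \eqref{e:D} with $\varsigma_i=1$ for all even $i$ add up to $\pm\prod_{i\text{ odd}}(f_if_{i+1}-\tau_i^2)$. In each factor $\epsilon_i\epsilon_{i+1}=-1$, and $r_i,r_{i+1}\leqslant e^{C\delta\ell}\tau_i^2$. By \eqref{e:f}, each factor is at most $-\tau_i^2/2$. So the product has modulus at least $e^{-4(k-1)L\ell-C\delta\ell}$. Every other term is at most $e^{-6kL\ell+C\delta\ell}$.

Again $[E-g_0,E+g_0]$ lies in a gap $G_m$. The height is $\pm1$ on $S_1$, has the opposite sign on the other odd $S_i$, and vanishes on the even ones. Proposition~\ref{p:label} gives $|m|\leqslant C\delta\ell$.

\medskip\noindent\emph{The length of the gap.}
In both cases $|G_m|<4e^{-L\ell/2}$. Otherwise some nearby energy in $G_m$ would be at distance at least $g=e^{-L\ell/2}$ from the spectrum. At this energy, $S_1$ would have height $\pm1$ and length greater than $\ell_g$. This contradicts Proposition~\ref{p:height}(iv). So the gaps are arbitrarily short, and (ii) follows since $\delta\ll\varepsilon$.
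\end{proof}

\subsection*{Proof of Theorem~\ref{t:sharp}}
Take $\mathcal U$ from Lemma~\ref{l:base}, and write $E_m$ for the midpoint of $G_m$. For $j\geqslant1$, let $\mathcal O_j\subset\mathcal U$ be the set of potentials having an open gap with
\[
|m|>j,\qquad\frac{-\log|G_m|}{|m|}<\frac{L(E_m)}{k^2}+\frac1j .
\]
Let $\mathcal O_j'\subset\mathcal U$ be the set of potentials having a gap with $0<|G_m|<e^{-j|m|}$.

The endpoints of an open gap with a given label move by at most the uniform norm of a perturbation. The exponent is continuous. Hence $\mathcal O_j$ and $\mathcal O'_j$ are open. They are dense in $\mathcal U$ by Lemma~\ref{l:base} and Proposition~\ref{p:gaps}.

Let $v$ belong to all these sets. Then (ii) holds. Passing to a subsequence, we also obtain gaps $G_{m_j}\to E_*$ with
\[
\limsup_{j\to\infty}\frac{-\log|G_{m_j}|}{|m_j|}\leqslant\frac{L(E_*)}{k^2}.
\]
We have $L(E_*)>0$ and $\omega(E_*)\leqslant k$. Theorem~\ref{t:upper} therefore forces $\omega(E_*)=k$, and shows that the limit exists and equals $L(E_*)/k^2$. This proves (i).\qed

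\end{document}
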